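# The sub-Riemannian Monge problem can have no solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete smooth sub-Riemannian structure of rank three, and compactly supported probability measures μ and ν with μ absolutely continuous, for which the quadratic Monge problem has no solution. Thus the Brenier–McCann theorem is false for general sub-Riemannian manifolds. We also prove that it holds for generic distributions of rank two, the remaining generic case.

## 1. Introduction

Let M be a connected, complete sub-Riemannian manifold, with smooth bracket-generating distribution D and distance d. Let μ and ν be compactly supported probability measures, with μ absolutely continuous. Does some map T with T#μ = ν minimize ∫d(x,Tx)² dμ?

The answer is known to be positive in the following cases:

- Heisenberg groups (Ambrosio–Rigot [5]).
- Two-generating distributions (Agrachev–Lee [2]).
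- Distances that are locally Lipschitz in charts off the diagonal (Figalli–Rifford [12]). By [11], this includes generic distributions of rank at least three. The paper [12] also treats dimension three.
- Analytic rank-two structures in dimension four with dim(D+[D,D]) = 3 (Badreddine [6]).

There are also metric results under non-branching and measure contraction hypotheses [9]. Han and Zhu [13] record the general existence problem as open in October 2026. Individual sub-Riemannian geodesics can branch [14, 17]. A counterexample requires much more: an optimal plan must be forced to split mass on a set of positive measure.

We answer the question in the negative.

**Theorem 1.** *There are a complete C^∞ sub-Riemannian structure of constant rank three on a Euclidean space M, a compact set E ⊂ M of positive Lebesgue measure, and continuous maps F₊, F₋ : E → M that differ at every point, with the following property. Let μ be normalized Lebesgue measure on E, and let ν = ½(F₊#μ + F₋#μ). For every p > 1, the unique optimal plan from μ to ν for the cost d^p is*
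$$\pi_0=\tfrac12(\mathrm{id},F_+)_\#\mu+\tfrac12(\mathrm{id},F_-)_\#\mu .$$

This plan is not induced by a map. For a continuous cost and an atomless source, the Monge infimum equals the Kantorovich minimum [16]. Hence **the Monge infimum is not attained**.

Our second result shows that this failure is exceptional. Let D³ be the span of brackets of length at most three.

**Theorem 2.** *Suppose that D has rank two, and that no nonconstant minimizing geodesic has an abnormal lift annihilating D³ at all times. Then, for μ and ν as in the opening question, the optimal plan for d² is unique and is induced by a map.*

The hypothesis holds whenever D³ = TM, for example for all (2,3,5) distributions. It also holds for a Whitney-open dense set of rank-two distributions, in every dimension and for every complete metric. Indeed, by [11], on such a set every nontrivial singular curve has corank one and minimal order. In rank two, minimal order means that at almost every time the lift does not annihilate D³.

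**Method.** We start from the mechanism behind the Brenier theorem of Borza, Klingenberg and Wood [7], which goes back to [5, 12]. A Kantorovich potential touches the cost, and the Lagrange multiplier rule converts its differential into the covector of the transporting geodesic. For Theorem 2, we run this argument without regularity of the cost.

The rule tests the potential only along the image of the differential of the endpoint map. For Theorem 1, we build a potential that, at every point of a set of positive measure, has a corner along a direction in that image. As in the examples of [7], mass moves by Heisenberg right translations, and optimality is certified through a planar projection.

The example has very large dimension and is not analytic. The problem remains open for analytic structures and for Carnot groups.

**Notation.** Put n = 2¹⁹ and m = 2n. The Heisenberg group is ℍ = ℝ^m × ℝ × ℝ^m, with
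$$(a,q,w)(a',q',w')=(a+a',\,q+q',\,w+w'+aq').$$
We regard it as a matrix group, with Lie algebra 𝔥. On ℝ^m we use the maximum norm.

## 2. A planar problem

Fix a smooth κ : ℝ → [0,1], supported in [0,10] and equal to 1 on [1,9]. Define
$$H(p)=\int\Big(1-\sqrt{1-p^2\kappa(t)^2}\Big)dt\quad(|p|\le\tfrac12),\qquad c(v)=\max_{|p|\le1/2}\,(pv-H(p)).$$
We have 8 ≤ H″ ≤ 16 and H′(½) > 4. Thus c is even and ½-Lipschitz, and c(0) = 0. On [−4,4], it is smooth with 1/16 ≤ c″ ≤ 1/8, and the maximizer satisfies H′(p) = v. For v ∈ ℝ^m put C(v) = Σc(v_i).

Given G > 10, put κ_k(t) = κ(t−kG) for 1 ≤ k ≤ m+1.

**Lemma 3.** *Let a curve (t,y) in ℝ² run from t = t₀ ≤ 0 to t = t₁ ≥ (m+2)G, and put v_k = ∫κ_k(t) dy. Its length is at least t₁ − t₀ + Σc(v_k). For prescribed v_k ∈ [−4,4], exactly one curve attains equality, up to reparametrization and translation in y.*

*Proof.* Let p_k be the maximizer defining c(v_k), and put Λ = Σp_kκ_k. The form √(1−Λ²) dt + Λ dy has norm one. Its integral along the curve is
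$$t_1-t_0+\sum_k\big(p_kv_k-H(p_k)\big).$$
This proves the bound. Equality forces the curve to follow the unit field (√(1−Λ²), Λ). Conversely, the integral curves of this field have ∫κ_k dy = H′(p_k), which equals v_k when |v_k| ≤ 4. ∎

## 3. A Nikodym-type set

For x = (a,q,w) and x′ = (a′,q′,w′), and a slope A(x) ∈ ℝ^m, write
$$\sigma=q'-q,\qquad r=w'-w-\sigma A(x).$$
Thus r measures how far (q′,w′) is from the line through (q,w) with slope A(x).

**Proposition 4.** *There are a compact set X ⊂ [0,1]^{2m+1} ⊂ ℍ of positive measure, continuous maps A : X → [0,1]^m and φ : X → ℝ, and constants γ ∈ (0,1) and C₀, such that for all x, x′ ∈ X,*
$$\Gamma:=\big[C(A(x)-a')-\varphi(x')\big]-\big[C(A(x)-a)-\varphi(x)\big]\ \ge\ |\sigma|-C_0|r|^\gamma. \tag{1}$$
*If r = 0 and x ≠ x′, the inequality is strict.*

The construction is inspired by Nikodym sets [15] and by digit constructions of Kakeya sets [18]. At each scale we mark thin strips, and we tilt the line through a point so that it quickly leaves the strips containing that point. High dimension makes the exit length decay faster than the oscillation of the potential. We also encode the digits of a in the slope, which gives strictness.

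### 3.1. Construction

Set
$$\lambda=8/n=4^{-8},\qquad \delta=\frac1{20n},\qquad K=5n^2,\qquad P=20n^3.$$
Fix an integer L with 3^L ≥ P⁴, and put ρ_k = 3^{−L^k} for k ≥ 0.

The *stages* are j = 1, 2, …, and *epoch* k consists of the stages L^k ≤ j < L^{k+1}. The *active* coordinates are 1,…,n in even epochs and n+1,…,2n in odd epochs.

Let x = (a,q,w) ∈ [0,1)^{2m+1}. Define e_k ∈ {0,1}^m as follows. If i is active in epoch k, then e_{k,i} is binary digit number ⌊k/2⌋+1 of a_i. Otherwise e_{k,i} = 0. Let z_k be the centre of the dyadic box of all points having the same e₀,…,e_{k−1} as a. For i active in epoch k,
$$e_{k,i}=1\iff a_i\ge z_{k,i}. \tag{2}$$

Starting with h₁ = 1, define recursively
$$\Delta_j=\frac1{4KP^jh_j},\qquad \theta_j=\sum_{L^k\le j}\rho_ke_k+\sum_{l<j}\Delta_l\mathbf 1_{I_l},\qquad Y_j=\{P^j(w-\theta_jq)\},$$
where braces denote coordinatewise fractional parts. The set I_j and the number h_{j+1} are given by these rules:

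- The *gate* at stage j is open if Y_{j,i} ∈ [δ,1−δ) for every active i.
- An active coordinate i is *marked* if {KY_{j,i}} < 1/n.
- I_j is the set of marked coordinates if the gate is open, and is empty otherwise.
- h_{j+1} = λh_j if I_j ≠ ∅, and h_{j+1} = h_j otherwise.

Since P is a multiple of Kn and of 1/δ, both conditions on coordinate i depend only on its *digit* ⌊PY_{j,i}⌋.

Put A(x) = lim θ_j and ω_j = Σ_{l≤j}(1+|I_l|). Define
$$U(x)=\sum_{j\ge1}4^{-\omega_j},\qquad \Psi(x)=\sum_{k\ge0}\big[C(\theta_{L^k}-\rho_ke_k-z_k)-C(\theta_{L^k}-z_k)\big],$$
$$\varphi(x)=C(A(x)-a)+\Psi(x)-U(x).$$

Because Pλ ≥ 4⁴,
$$\Delta_{j+1}\le4^{-4}\Delta_j,\qquad \frac{P^{-j}}{4K}\le\Delta_j\le4^{-4j}. \tag{3}$$
In particular, A and φ are bounded Borel functions, and A takes values in [0,1]^m.

Suppose that i is active at a stage j of epoch k. After that epoch, coordinate i of the slope stays unchanged until stage L^{k+2} > Lj. Hence
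$$A_i-\theta_{j,i}=\sum_{\substack{j\le l<L^{k+1}\\ i\in I_l}}\Delta_l+\epsilon,\qquad 0\le\epsilon\le3\cdot3^{-Lj}\le3P^{-4j}. \tag{4}$$
By (3) and (4),
$$\Delta_j\le A_i-\theta_{j,i}\le2\Delta_j\qquad\text{for } i\in I_j. \tag{5}$$

### 3.2. The set X

Fix (a,q), and let w be uniformly distributed. We have
$$Y_{j+1}=PY_j-P^{j+1}(\theta_{j+1}-\theta_j)q\pmod 1,$$
and the shift depends only on the digits at stages up to j. By induction, Y_j is uniform and independent of all earlier digits. So the variables |I_j| are independent and identically distributed, with
$$\mathbb E|I_j|\le1,\qquad \mathbb P(I_j\ne\emptyset)\ge1-e^{-1}-2n\delta>\tfrac12 .$$

It follows that almost every x satisfies the following for all sufficiently large j and k:
$$\omega_j\le3j,\qquad h_j\le\lambda^{j/2}=4^{-4j}, \tag{6}$$
$$\operatorname{dist}(w_i-\theta_{j,i}q,\;P^{-j-1}\mathbb Z)\ge P^{-2j}\quad\text{for all } i, \tag{7}$$
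$$|a_i-z_{k,i}|\ge2^{-k}\quad\text{for all } i \text{ active in epoch } k. \tag{8}$$
Here (6) is the strong law of large numbers. Conditions (7) and (8) follow from Borel–Cantelli, since they fail on sets of measure O(P^{−j}) and O(2^{−k/2}).

Take j₀ so large that the set where (6)–(8) hold for all j ≥ j₀ and all L^k ≥ j₀ has positive measure. We also take j₀ large relative to the implied constants in §3.3, which do not depend on it.

Restrict to a subset of positive measure on which all I_j with j ≤ j₀ and all e_k with L^k ≤ j₀ are constant. By Lusin's theorem, it contains a compact set X of positive measure on which A and φ are continuous.

### 3.3. Proof of Proposition 4

Let x, x′ ∈ X, and use primes for the data of x′. Let j be the first stage at which their data differ, meaning that I_j ≠ I′_j, or that j = L^k and e_k ≠ e′_k. Then j > j₀. If there is no such stage, put j = ∞. Write
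$$\Gamma=\Gamma_0+U(x')-U(x),\qquad \Gamma_0=C(A-a')-C(A'-a')+\Psi(x)-\Psi(x').$$
Since ω_l ≥ l, we have U(x′) − U(x) = O(4^{−j}).

**Step 1. If 1 ≤ l ≤ j is an integer and |r| ≤ P^{−3l}, then |σ| ≤ h_l.**

We have |σ| ≤ 1 = h₁. Suppose that |σ| ≤ h_s for some s < l. If I_s is empty, then h_{s+1} = h_s. Otherwise choose i ∈ I_s = I′_s. Since θ_s = θ′_s and i is marked for both points, the number
$$\tau=KP^s\big((A_i-\theta_{s,i})\sigma+r_i\big)$$
is within 1/n of an integer. We have KP^s|r| ≤ 1/n, so (5) gives |τ| ≤ ½ + 1/n. Thus |τ| ≤ 1/n. The lower bound in (5) now gives |σ|/(4h_s) ≤ 2/n, that is, |σ| ≤ h_{s+1}.

**Step 2. Let k be the first index with e_k ≠ e′_k. Then**
$$\Gamma_0\ge\frac{2^{-k}\rho_k}{32}-O(4^{-4j}), \tag{9}$$
**where the first term is omitted if there is no such k.**

In the formulas for A, A′, Ψ(x) and Ψ(x′), delete all terms Δ_l1_{I_l} and Δ′_l1_{I′_l} with l ≥ j. Each slope changes by O(4^{−4j}). Since c″ is bounded on [−4,4], the term of Ψ with index s changes by O(ρ_s4^{−4j}). So Γ₀ changes by O(4^{−4j}).

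If there is no k, the resulting expression is zero. Otherwise the terms of Ψ with index below k cancel. Deleting ρ_se_s and ρ_se′_s for all s > k costs O(ρ_{k+1}). Since z_k = z′_k, what remains is, for a common vector θ,
$$\begin{aligned}&\big[C(\theta+\rho_ke_k-a')-C(\theta+\rho_ke_k'-a')\big]-\big[C(\theta+\rho_ke_k-z_k)-C(\theta+\rho_ke'_k-z_k)\big]\\&\qquad=\rho_k\sum_i c''(\zeta_i)\,(e'_{k,i}-e_{k,i})(a'_i-z_{k,i}),\end{aligned}$$
with ζ_i ∈ [−4,4]. By (2), every summand is nonnegative. By (8), the total is at least 2^{−k}ρ_k/16. This absorbs O(ρ_{k+1}), because ρ_{k+1} = ρ_k^L and L^k > j₀. Thus (9) holds.

**Step 3. If j < ∞ and |r| ≤ P^{−3j}, then Γ > |σ|.**

By Step 1 and (6), |σ| ≤ h_j ≤ 4^{−4j}.

Suppose first that j = L^k and e_k ≠ e′_k. As 2^k ≤ j, inequality (9) gives
$$\Gamma\ge\frac{3^{-j}}{32j}-O(4^{-j})>4^{-4j}.$$

In the remaining case, θ_j = θ′_j and I_j ≠ I′_j. We claim that *every active coordinate i ∉ I_j has the same stage-j digit for x and x′*. Let
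$$\beta=\operatorname{dist}(w_i-\theta_{j,i}q,\;P^{-j-1}\mathbb Z).$$
It suffices to prove
$$|(A_i-\theta_{j,i})\sigma+r_i|<\beta. \tag{10}$$
By (7), the contributions of r_i and of the remainder ϵ in (4) total less than β/2. So we may assume that the sum in (4) is nonempty.

Let s > j be the first later stage with I_s ≠ ∅. It lies in the same epoch as j. We have θ_{s,i} = θ_{j,i} and h_s ≥ λh_j. The gate of x is open at stage s, and P^{−j−1}ℤ ⊂ P^{−s}ℤ. Therefore β ≥ δP^{−s}. The sum in (4) contributes at most
$$2\Delta_sh_j\le\frac{P^{-s}}{2K\lambda}\le\frac{\delta P^{-s}}2\le\frac\beta2 .$$
This proves (10), and hence the claim.

If I_j were empty, the claim would give I′_j = I_j. So I_j is nonempty and the gate of x is open. The active coordinates outside I_j are then unmarked for x, and by the claim also for x′. Hence I′_j is a proper subset of I_j, and ω′_j ≤ ω_j − 1. Using (6),
$$U(x')-U(x)\ge\big(4-\tfrac43\big)4^{-\omega_j}\ge2\cdot4^{-3j}.$$
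With (9), this gives Γ ≥ 2·4^{−3j} − O(4^{−4j}) > |σ|.

**Step 4. The remaining pairs.**

If j = ∞ and r = 0, then a = a′, and Step 1 gives σ = 0. Thus x = x′. Together with Step 3, this proves all the assertions for r = 0.

Define γ by P^{3γ} = 4. Pairs with |r| > P^{−3} satisfy (1) for large C₀, by boundedness. For every other pair not yet treated, there is an integer 1 ≤ l < j with
$$P^{-3(l+1)}<|r|\le P^{-3l}.$$
Step 2 gives Γ ≥ −O(4^{−l}). Step 1 and (6) give |σ| ≤ h_l ≤ 4^{j₀−l}. Since 4^{−l} ≤ 4|r|^γ, inequality (1) follows for a suitable C₀. ∎

## 4. An almost flat connection

We must make every direction of ℍ accessible by brackets without spoiling (1). The device is a connection that is flat to high order on a set of positive measure, in the spirit of Alberti's Lusin-type theorem [4].

Fix an integer N ≥ 4/γ. Let B = ℝ × 𝔥^N, with coordinates b = (s,ξ₁,…,ξ_N). On B × ℍ, with points (b,g), define
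$$X_0=\partial_s+\sum_{k<N}\xi_{k+1}\cdot\partial_{\xi_k}+\xi_1g,\qquad X_i=\partial_{\xi_{N,i}}\quad(1\le i\le2m+1).$$
Here ξ₁g denotes the right-invariant field on ℍ determined by ξ₁. Repeated brackets with X₀ produce all the ∂_{ξ_{k,i}}, and then all right-invariant fields. So these fields are bracket generating.

Declare their projections to B orthonormal. Then B is the standard jet-space Carnot group. Its distance d_B is doubling, and Lebesgue measure is a Haar measure.

For a horizontal curve α in B, let hol(α) be the final value of the solution of ġ = ṡξ₁g with g(0) = 1.

**Lemma 5.** *There are a compact set B₀ ⊂ B of positive measure and a continuous map S : B₀ → ℍ such that*
$$S(b)^{-1}\operatorname{hol}(\alpha)\,S(b')=1+O(\varepsilon^{N/2}) \tag{11}$$
*for every horizontal curve α of length ε ≤ 1 from b′ ∈ B₀ to b ∈ B₀.*

*Proof.* First consider a horizontal loop of length ε in a fixed bounded set. Let Q(s) be the 𝔥-valued polynomial of degree at most N−1 whose derivatives Q^{(k−1)} equal ξ_k at the initial point. Downward induction on k gives
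$$\xi_k-Q^{(k-1)}(s)=O(\varepsilon^{N-k+1})$$
along the loop. Let W(s) solve W′ = QW, with W = 1 at the initial value of s. Then g̃ = W(s)^{−1}g satisfies
$$\dot{\tilde g}=\dot s\,W^{-1}(\xi_1-Q(s))W\,\tilde g .$$
Since s returns to its initial value, the loop has holonomy 1 + O(ε^{N+1}).

Next we use the random-radius partition argument (compare [8]). Fix a closed ball Ω ⊂ B. For each j ≥ 1, choose an ordered maximal 2^{−j}-separated subset 𝒩_j of Ω. For R ∈ [2^{−j}, 2^{1−j}], put
$$\Omega_j(R)=\{b\in\Omega:\ |d_B(b,o)-R|\le4^{-j}\text{ for some }o\in\mathcal N_j\}.$$
By doubling, only boundedly many o are relevant to any given b. Averaging over R therefore gives a radius R_j with |Ω_j(R_j)| = O(2^{−j}). For large j₁, there is thus a compact set B₀ ⊂ Ω of positive measure that avoids Ω_j(R_j) for all j ≥ j₁.

Let o_j(b) be the first point of 𝒩_j within distance R_j of b. If b, b′ ∈ B₀ and d_B(b,b′) ≤ 4^{−j}, then o_l(b) = o_l(b′) for j₁ ≤ l ≤ j.

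Fix a base point, and fix a shortest path for each ordered pair of points. Let α_b be the concatenation that runs from the base point through o_{j₁}(b), o_{j₁+1}(b), … to b. Its tail after o_j(b) has length O(2^{−j}). Define S(b) = hol(α_b).

If ε > 4^{−j₁}, then (11) follows from boundedness, and if ε = 0 it is trivial. Otherwise choose j ≥ j₁ with 4^{−j−1} < ε ≤ 4^{−j}. The paths α_b and α_{b′} agree up to o_j(b). Their tails and α form a loop of length O(2^{−j}) = O(√ε). The left side of (11) is the holonomy of this loop, conjugated by a bounded element. This proves (11), which also implies that S is continuous. ∎

## 5. Proof of Theorem 1

### The structure

Fix G ≥ m + 20 + 2 max_X|φ|, and put ℓ = (m+3)G. Consider the left-invariant fields on ℍ given by
$$V_k=\partial_{a_k}\quad(k\le m),\qquad V_{m+1}=\partial_q+a\cdot\partial_w .$$
Let M = ℝ² × B × ℍ, with coordinates (t,y,b,g). Declare the following fields orthonormal:
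$$Z_1=\partial_t,\qquad Z_2=\partial_y+\sum_{k=1}^{m+1}\kappa_k(t)V_k,\qquad Z_3=\eta\sum_{i=0}^{2m+1}t^iX_i .$$
The small constant η > 0 will be chosen last.

The t, y and s components show that these fields are everywhere independent. The iterated brackets of Z₁ with Z₃, together with Z₃, span all the X_i. So the distribution is bracket generating.

Along a horizontal curve of bounded length, t, y, s and ξ_N stay bounded. Then ξ_{N−1},…,ξ₁ and finally g stay bounded too. Hence the structure is complete.

### The measures

Let
$$E=\{\mathbf x=(t,y,b,S(b)x):\ t\in[-1,0],\ y\in[0,1],\ b\in B_0,\ x\in X\}.$$
This set is compact. It has positive measure, since left translations in ℍ preserve Lebesgue measure. Define continuous functions on E by
$$f(\mathbf x)=t-\varphi(x),\qquad T(\mathbf x)=t+\ell-C(A(x)-a)-c(1).$$
Note that T ≥ (m+2)G.

Take the extremal planar curve of Lemma 3 that starts at (t,y), ends at time T(**x**), and has
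$$(v_1,\dots,v_m)=A(x)-a,\qquad v_{m+1}=\pm1 .$$
Lift it from **x** using only Z₁ and Z₂, and let F_±(**x**) be the endpoint. The lift has length ℓ. Its endpoint has B-component b and ℍ-component
$$S(b)\,\big(A(x),\ q\pm1,\ w\pm A(x)\big). \tag{12}$$
The maps F_± are continuous and differ at every point.

**Lemma 6.** *If η is small enough, then for all* **x**, **x**′ *∈ E,*
$$d(\mathbf x',F_\pm(\mathbf x))\ge\ell+f(\mathbf x)-f(\mathbf x'). \tag{13}$$
*Equality is possible only if* **x** *and* **x**′ *differ at most in their t-coordinates.*

*Proof.* Write A = A(x), and let ℓ′ be the right side of (13). Then
$$\ell'=T(\mathbf x)-t'+C(A-a)+c(1)+\varphi(x')-\varphi(x). \tag{14}$$
Consider a horizontal curve from **x**′ to F_±(**x**) of length at most ℓ′. Note that ℓ′ ≤ 2ℓ. Let u₁, u₂, u₃ be its controls, let Π be the length of its planar projection, and put J = ∫|u₃|. All implied constants below are independent of η.

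By Minkowski's inequality, the curve has length at least √(Π²+J²). Hence
$$\ell'\ge\text{length}\ge\Pi+\frac{J^2}{4\ell}. \tag{15}$$
Since |t| ≤ 2ℓ+1 along the curve, its projection α to B has length ε = O(ηJ). For small η, we have ε ≤ 1.

By (14) and the choice of G,
$$\Pi<T(\mathbf x)-t'+2(G-10).$$
So the curve never returns to the support of κ_k after reaching the support of κ_{k+1}. Put v_k = ∫κ_k dy and v = (v₁,…,v_m).

The field Z₃ acts on g by left multiplication, and Z₂ acts by right multiplication. The final ℍ-component is therefore
$$\operatorname{hol}(\alpha)\,S(b')\,x'\,(v,0,0)(0,v_{m+1},0).$$
Comparing with (12) and applying Lemma 5, we obtain
$$\big(a'+v,\ q'+v_{m+1},\ w'+(a'+v)v_{m+1}\big)=(A,\ q\pm1,\ w\pm A)+O(\varepsilon^{N/2}).$$
With σ and r as in Section 3, this gives
$$v=A-a'+O(\varepsilon^{N/2}),\qquad v_{m+1}=\pm1-\sigma+O(\varepsilon^{N/2}),\qquad r=O(\varepsilon^{N/2}).$$
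Since c is even and ½-Lipschitz, Lemma 3 and (14) yield
$$\Pi\ge\ell'+\Gamma-\tfrac12|\sigma|-O(\varepsilon^{N/2}). \tag{16}$$

By (1) and Nγ ≥ 4, it follows that Π ≥ ℓ′ − O(ε²) ≥ ℓ′ − O(η²J²). For sufficiently small η, this is compatible with (15) only if J = 0.

Thus ε = 0, b′ = b and r = 0. If x′ ≠ x, the strict part of Proposition 4 and (16) would give Π > ℓ′. So x′ = x, and the curve has length exactly ℓ′. This proves (13).

Finally, the planar projection attains equality in Lemma 3. It has the same values v_k and the same endpoint as the curve defining F_±(**x**). Both curves have constant y on {t ≤ 0}, so uniqueness in Lemma 3 gives y′ = y. ∎

### Uniqueness of the plan

Taking **x**′ = **x** in Lemma 6 shows that d(**x**,F_±(**x**)) = ℓ. The lemma also gives
$$d(\mathbf x',F_\pm(\mathbf x))=\ell\ \text{ and }\ f(\mathbf x')\le f(\mathbf x)\quad\Longrightarrow\quad\mathbf x'=\mathbf x. \tag{17}$$
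Indeed, the hypotheses force equality in (13) and f(**x**′) = f(**x**). The two points then differ at most in t, and equality of f forces t′ = t.

By (17), every z ∈ F₊(E) ∪ F₋(E) is the image of exactly one point of E. Call this point R(z). The map R has compact graph, so it is continuous, and R#ν = μ.

Let π be any plan from μ to ν. Integrating
$$d(\mathbf x',z)\ge\ell+f(Rz)-f(\mathbf x')$$
gives ∫d dπ ≥ ℓ. By Jensen's inequality, ∫d^p dπ ≥ ℓ^p, and π₀ attains this value.

If π also attains it, strict convexity gives d = ℓ almost everywhere. Then f(Rz) ≤ f(**x**′) almost everywhere. The two sides have equal integrals, so they are equal almost everywhere. By (17), **x**′ = Rz almost everywhere. Therefore π = (R,id)#ν = π₀. ∎

## 6. Proof of Theorem 2

By Kantorovich duality, there is a continuous ψ on supp ν with the following property. Put
$$\phi(x)=\min_{y\in\operatorname{supp}\nu}\big(\tfrac12d(x,y)^2-\psi(y)\big),$$
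and call y a *partner* of x if it attains the minimum. Then every optimal plan is concentrated on pairs (x,y) in which y is a partner of x. It suffices to show that almost every x has only one partner.

Let y ≠ x be a partner of x. Choose a constant-speed minimizer from x to y, with control u in an orthonormal frame f₁, f₂ defined near that arc. For small v ∈ L²([0,1],ℝ²), let F(v) be the initial point of the trajectory with control u+v that ends at y. Work in a chart centred at x, and take derivatives of F at 0. We have the touching inequality
$$\phi(F(v))\le\phi(x)+\langle u,v\rangle+\tfrac12\|v\|^2. \tag{18}$$

**Step 1. Second-order variations supply the missing directions.**

Put W = Im dF and V = ker dF ∩ u^⊥. Define Q : V → T_xM/W by Q(v) = ½d²F(v,v) mod W. Choose v₀ ∈ V at which dQ has maximal rank. We claim that dQ(v₀) is onto.

Otherwise, some covector χ ≠ 0 annihilates W and Im dQ(v₀). For v ∈ ker dQ(v₀), we have dQ(v₀+sv)v = 2sQ(v). Maximality of the rank therefore forces χQ(v) = 0. So χd²F vanishes on a subspace of finite codimension in ker dF, and both ±χd²F have finite index there.

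Let χ(t) be the associated abnormal lift, and write f_v = v₁f₁ + v₂f₂ for v ∈ ℝ². The generalized Legendre condition ([3]; [1, Chapter 12]) states that finite index forces the form
$$v\mapsto\langle\chi(t),[[f_{u(t)},f_v],f_v]\rangle$$
to be semidefinite, with a prescribed sign, for almost every t. Applied to both χ and −χ, it shows that this form vanishes.

In rank two, χ(t) annihilates [f₁,f₂]. By differentiation, it also annihilates [f_{u(t)},[f₁,f₂]] for almost every t. Taking v perpendicular to u(t) in the form above gives the remaining bracket of length three. Thus χ(t) annihilates D³ almost everywhere, and by continuity everywhere. This contradicts the hypothesis and proves the claim.

Consequently, the map (v,w) ↦ ½d²F(v,v) + dF(w) on V × L² is a submersion at (v₀,0). Restrict it to a finite-dimensional affine subspace through that point on which it is a local diffeomorphism. For fixed h ∈ L², the maps
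$$(v,w)\mapsto\varepsilon^{-2}F\big(\varepsilon v+\varepsilon^2(w+h)\big)$$
converge locally in C¹ to this diffeomorphism plus dF(h).

By (18), there are therefore a closed ball 𝔅 of positive radius not containing 0 and a constant C₁, both independent of h, such that for all sufficiently small ε,
$$\phi(z)\le\phi(x)+\varepsilon^2\big(\langle u,h\rangle+C_1\big)\qquad\text{for all } z\in\varepsilon^2\big(\mathfrak B+dF(h)\big). \tag{19}$$

**Step 2. Approximate differentiability.**

With h = 0, (19) bounds φ(z) − φ(x) by a multiple of |z−x| on a truncated open cone with vertex x. So the points having a partner other than themselves are covered by countably many compact sets E_i, each in a chart, on which this bound holds with a fixed convex cone, radius and constant. We may take the diameter of E_i to be smaller than that radius.

After subtracting a linear function, φ|E_i is nonincreasing for the order defined by the cone. A bounded monotone function on a subset extends monotonically to the whole coordinate space, by taking suprema. Functions monotone with respect to a convex cone with nonempty interior are differentiable almost everywhere [10]. Thus φ agrees on E_i with a function that is differentiable almost everywhere.

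**Step 3. The multiplier rule.**

Let x ∈ E_i be a density point at which that function has a differential ζ. Consider any partner y ≠ x and any minimizer to it. For small ε, the ball in (19) meets E_i. Letting ε → 0 gives
$$\zeta(dF(h))\le\langle u,h\rangle+C_2\qquad\text{for all } h\in L^2,$$
with C₂ independent of h. By linearity, ζ∘dF = ⟨u,·⟩.

By the Lagrange multiplier rule [1, Chapter 8], the minimizer is the normal geodesic with initial covector −ζ. So x has at most one partner other than itself.

Finally, let Σ be the closed set of points that are their own partners. For x, x′ ∈ Σ, we have |φ(x) − φ(x′)| ≤ ½d(x,x′)². By Fubini's theorem, almost every x ∈ Σ ∩ E_i is an accumulation point of Σ ∩ E_i along the integral curve of each field of a local frame. At such a point, ζ annihilates D_x. The normal geodesic with covector −ζ is then constant, so x has no other partner.

Thus almost every point has exactly one partner. ∎
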